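\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\iu}{{\rm i}}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Absolutely continuous spectrum for mixing potentials]{Absolutely continuous spectrum for one-dimensional Schr\"odinger operators with mixing potentials}
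\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct bounded ergodic potentials, with positive entropy and exponentially decaying correlations, for which the one-dimensional Schr\"odinger operator has an interval of purely absolutely continuous spectrum. On the lattice, they can be taken H\"older continuous over any subshift without a fixed point, and every aperiodic ergodic system is isomorphic to a potential with such an interval. On the line, the interval is the whole positive half-axis. We require the Weyl function to continue analytically through a band and we solve for the potential. A uniqueness argument for Weyl functions shows that, over a mixing subshift of finite type, the exponential tails of the construction cannot be made super-exponential.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the extended states of ergodic Schr\"odinger operators in dimension one,
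\[
(H_\omega\psi)(n)=\psi(n+1)+\psi(n-1)+V_\omega(n)\psi(n)\quad\text{on }\ell^2(\Z),
\]
and of their counterparts on $L^2(\R)$. Here $V_\omega(n)=f(T^n\omega)$, where $T$ is an invertible ergodic transformation and $f$ is a bounded real function. We ask how chaotic the potential can be if $H_\omega$ is to keep some absolutely continuous spectrum.

Kotani theory gives strong restrictions. Such a potential is determined by its values on a half-line~\cite{Ko84,Si83}, and it is periodic if it takes finitely many values~\cite{Ko89}. Remling~\cite{Re} extended these facts to individual operators. The Kotani--Last conjecture asserted that the potential must be almost periodic. It was disproved by Avila~\cite{Av}, and other counterexamples, for Jacobi matrices or Schr\"odinger operators, were given in~\cite{VY,YZ,DY}. The most chaotic one that we know is Avila's weakly mixing potential on the line. To our knowledge, it has remained open whether absolutely continuous spectrum is compatible with mixing, or with positive entropy.

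The results on chaotic potentials suggest that it is not. Localization holds for Anderson models on the line with any non-trivial bounded single-site law, as shown by Damanik, Sims and Stolz~\cite{DSS} for Schr\"odinger operators and by Zalczer~\cite{Za} for Dirac operators; see also~\cite{Bu} and the review~\cite{Bou}. These proofs rest on inverse spectral theory. In~\cite[Lemma~3.2]{Za}, if the reflection coefficient of a compactly supported perturbation vanishes on a band, analytic continuation makes the perturbed and unperturbed Weyl functions equal, so that the perturbation is zero. For H\"older potentials over a subshift of finite type, Avila, Damanik and Zhang~\cite{ADZ} proved that the Lyapunov exponent is positive outside a discrete set, provided the subshift has a fixed point. Some hypothesis of this kind is needed to exclude periodic potentials, and one might expect mixing to be enough.

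We show that these expectations are false: absolutely continuous spectrum puts no restriction on the isomorphism class of the dynamics, and the fixed point in~\cite{ADZ} is necessary. The lemma of~\cite{Za} can be read as a statement on the equation ``reflection $=0$ on a band''. For a compactly supported perturbation, this equation propagates to all energies and has only the trivial solution. For a perturbation with exponential tails, the continuation may stop before it reaches the other bands. The equation then has many solutions, and we find them by a contraction argument.

Two earlier lines of work are close to ours. Izrailev and Krokhin~\cite{IK} designed correlated potentials whose Lyapunov exponent vanishes on an interval to second order in the disorder; the cancellation obtained here is exact. On the line, our potentials are limits of multi-solitons, a class studied in~\cite{Ma,GKZ} and, together with its translation-invariant measures, in~\cite{Ko08}. Disordered members of this class are considered, heuristically or numerically, in the theory of soliton gases~\cite{EKMV,DZZ}. What we add is a construction that is local in the positions of the solitons.

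The results are stated in Section~\ref{sec:2}. In Section~\ref{sec:3}, we cancel the reflection for Jacobi equations with energy-dependent coefficients. Section~\ref{sec:4} reduces the lattice problem to these equations, and Section~\ref{sec:5} treats the line. In Section~\ref{sec:6}, we find a decay rate beyond which the uniqueness argument applies again. Appendix~\ref{app} collects the facts of Weyl--Titchmarsh theory that we use.

\section{Model and results}\label{sec:2}

For a bounded real potential $V$ on $\Z$ or on $\R$, we write $H$ for the operator above or for $-\dd^2/\dd x^2+V$.

\begin{defi}
The potential $V$ is \emph{transparent} on a non-empty open interval $I$ if, for every $E\in I$, all the solutions of $H\psi=E\psi$ are bounded.
\end{defi}

In that case $I\subset\sigma(H)$ and the spectrum of $H$ is purely absolutely continuous in $I$ (Appendix~\ref{app}).

A \emph{subshift} is a non-empty closed shift-invariant set $\Omega\subset\mathcal A^\Z$, with $\mathcal A$ finite, and $T$ is then the shift. For $f:\Omega\to\R$, let
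\[
\var_nf=\sup\{|f(\omega)-f(\omega')|:\ \omega_j=\omega'_j\text{ for }|j|\leq n\}.
\]
The function $f$ is \emph{H\"older} if $\var_nf\leq C\e^{-Kn}$ for some $C,K>0$.

\begin{theorem}[H\"older potentials]\label{thm:shift}
Let $\Omega$ be a subshift on which $T$ has no fixed point. There exist a non-constant H\"older function $f$ and an interval $I$ such that $V_\omega$ is transparent on $I$ for every $\omega\in\Omega$.
\end{theorem}

Suppose that $\Omega$ is a mixing subshift of finite type and that $\mu$ is the equilibrium state of a H\"older function, for instance the measure of maximal entropy. Then $(\Omega,T,\mu)$ is Bernoulli, and correlations of H\"older observables decay exponentially~\cite{Bow}. The process $V_\omega$ is a non-trivial factor of this system, so it is Bernoulli too~\cite{Or}. In particular, it is mixing and has positive entropy. The simplest example is the set of sequences of $0$ and $1$ which contain neither $11$ nor $000$.

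According to~\cite[Theorem~1.1]{ADZ}, if a subshift of finite type has a fixed point and carries a fully supported ergodic measure with local product structure, then the Lyapunov exponent of any non-constant H\"older potential vanishes only on a discrete set. This applies to equilibrium states and excludes absolutely continuous spectrum. We thus have a dichotomy.

\begin{coro}
Let $\Omega$ be a mixing subshift of finite type, with the equilibrium state of a H\"older function. A non-constant H\"older $f$ for which $H_\omega$ almost surely has some absolutely continuous spectrum exists if and only if $T$ has no fixed point.
\end{coro}

Without any regularity requirement on $f$, every dynamics occurs.

\begin{theorem}[Arbitrary dynamics]\label{thm:univ}
Let $T$ be an invertible ergodic measure-preserving transformation of a standard non-atomic probability space $(\Omega,\mu)$. There exist a bounded measurable $f$ and an interval $I$ such that, on an invariant set of full measure, $\omega\mapsto V_\omega$ is injective and $V_\omega$ is transparent on $I$. In particular, the process $V_\omega$ is isomorphic to $(\Omega,T,\mu)$.
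\end{theorem}

On the line, we can protect all positive energies at once. Let $\mathcal X_L$ be the family of subsets of $\R$ that are unbounded in both directions and whose points are at mutual distance at least $L$.

\begin{theorem}[Random solitons]\label{thm:line}
There exist $L,C,c>0$ and a measurable map $X\mapsto V_X$, from $\mathcal X_L$ to the real-analytic functions bounded by $C$, which commutes with translations and has the following properties.
\begin{enumerate}
\item $V_X$ is transparent on $(0,+\infty)$.
\item $V_X\leq-2$ on $X$, and $V_X>-1$ halfway between consecutive points of $X$.
\item $|V_X(x)-V_{X'}(x)|\leq C\e^{-c\dist(x,X\triangle X')}$ for all $X,X'\in\mathcal X_L$ and $x\in\R$.
\end{enumerate}
\end{theorem}

Take for $X$ the stationary renewal process with gaps uniform on $[L,2L]$. This process is exponentially strongly mixing, hence a $K$-system. By (2), $V_X$ is a non-trivial factor of it, so it is mixing with positive entropy. By (3), its correlations decay exponentially. The scaling $\varepsilon^2V_X(\varepsilon x)$ makes the potential as small as we wish.

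All these potentials are deterministic in the sense of Kotani, as they must be: the values on a half-line encode the other half through exponentially small corrections. Our last result says that these corrections cannot be too small. We write $\gamma(E)$ for the Lyapunov exponent.

\begin{theorem}[Fast decay]\label{thm:fast}
Let $\Omega$ be a mixing subshift of finite type, with a fully supported ergodic measure. Suppose that $f$ is not constant and that $\var_nf\leq C\e^{-Kn}$ with $K>2\log(2\|f\|_\infty+5)$. Then $\gamma(E)>0$ for almost every $E$, and almost surely $H_\omega$ has no absolutely continuous spectrum.
\end{theorem}

In the first three theorems, we make no claim on the spectrum outside the transparent interval. In particular, we do not decide whether a potential of positive entropy can have a spectrum which is absolutely continuous \emph{everywhere}, as is the case for the weakly mixing example of~\cite{Av}.

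The lattice potentials consist of wells separated by high barriers. The barriers carry the randomness. Once they are eliminated, we are left with a Jacobi equation which is nearly free on one band. Each cell has two adjustable parameters, the depth of its well and the height of its barrier, and this is exactly the number needed to cancel the reflection on the whole band. The letter $C$ denotes constants which may change from line to line.

\section{Cancellation of the reflection}\label{sec:3}

Let $c=(c_j)_{j\in\Z}$ be a sequence of labels in a measurable space $\mathcal C$. We consider the equation
\begin{equation}\label{jac}
a_ju_{j+1}+a_{j-1}u_{j-1}+b_ju_j=\zeta u_j,
\end{equation}
whose coefficients depend on the energy $\zeta$ and on real parameters $\alpha_j,\beta_j$ through
\begin{equation}\label{coef}
a_j^2=1+\alpha_j+p(c_j,\alpha_j,\zeta),\qquad
b_j=\beta_j+q(c_j,\alpha_j,\zeta)+\tilde q(c_{j-1},\alpha_{j-1},\zeta).
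\end{equation}
The functions $p,q,\tilde q$ are measurable in the label, holomorphic near $\{|\alpha|\leq1/2,\ |\zeta|\leq8\}$, and real for real $\alpha$ and $\zeta$.

\begin{prop}\label{prop:cancel}
There is an absolute constant $\varepsilon>0$ with the following property. If $|p|,|q|,|\tilde q|\leq\varepsilon$ on the above set, one can choose $\alpha_j(c),\beta_j(c)\in[-1/4,1/4]$ so that:
\begin{enumerate}
\item the map $c\mapsto(\alpha,\beta)$ is measurable and commutes with the shift;
\item if $c_i=c'_i$ for $|i-j|<N$, then $|\alpha_j(c)-\alpha_j(c')|+|\beta_j(c)-\beta_j(c')|\leq2^{-N}$;
\item for every $\zeta\in(-2,2)$ and every choice of the signs of the $a_j$, all the solutions of~\eqref{jac} are bounded.
\end{enumerate}
\end{prop}

\subsection{The Riccati equation}
Put $\zeta=z+1/z$. The ratios $m_j=a_ju_{j+1}/u_j$ of a solution satisfy
\begin{equation}\label{ric}
m_j+\frac{a_{j-1}^2}{m_{j-1}}+b_j=z+\frac1z.
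\end{equation}
In the free case, $m_j=z$ is the Weyl function at $+\infty$ for $|z|<1$ and the Weyl function at $-\infty$ for $|z|>1$. After a perturbation, these two functions no longer match on the unit circle, and the mismatch measures the reflection. We therefore look for a solution of~\eqref{ric} which is holomorphic across the circle.

Let $\W$ be the Banach algebra of Laurent series $y=\sum_ny_nz^n$ with \emph{real} coefficients and finite norm $\|y\|=\sum_n2^{|n|}|y_n|$. Our unknowns are $\xi_j=(y_j,\alpha_j,\beta_j)\in\W\times\R^2$, with $\|\xi_j\|=\max(\|y_j\|,|\alpha_j|,|\beta_j|)$. We set $m_j=z(1+y_j)$, and we abbreviate~\eqref{coef} as $a_j^2=1+\alpha_j+p_j$ and $b_j=\beta_j+q_j$. After multiplication by $z$, equation~\eqref{ric} becomes
\begin{equation}\label{lin}
z^2y_j-y_{j-1}+\alpha_{j-1}+z\beta_j=g_j,
\end{equation}
with
\begin{equation}\label{defg}
g_j=g_j(c,\xi)=\frac{y_{j-1}(\alpha_{j-1}-y_{j-1})-p_{j-1}}{1+y_{j-1}}-zq_j .
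\end{equation}

\begin{lemma}\label{lem:lin}
For every bounded sequence $(g_j)$ in $\W$, equation~\eqref{lin} has a solution $\xi=\mathcal Gg$, where $\mathcal G$ is linear, commutes with the shift and satisfies
\[
\|(\mathcal Gg)_j\|\leq4\sum_{i\in\Z}4^{-|i-j|}\|g_i\|.
\]
\end{lemma}

\begin{proof}
The coefficient of $z^n$ in~\eqref{lin} reads
\[
y_{j,n-2}-y_{j-1,n}+\alpha_{j-1}\delta_{n,0}+\beta_j\delta_{n,1}=g_{j,n}.
\]
The equations with $n\geq2$ and those with $n\leq-1$ are solved respectively by
\[
y_{j,n}=\sum_{k\geq0}g_{j-k,\,n+2+2k}\quad(n\geq0),\qquad
y_{j,n}=-\sum_{k\geq0}g_{j+1+k,\,n-2k}\quad(n\leq-1).
\]
The equations with $n=0$ and $n=1$ then give
\[
\alpha_{j-1}=\sum_{k\in\Z}g_{j-k,\,2k},\qquad\beta_j=\sum_{k\in\Z}g_{j-k,\,2k+1}.
\]
The $k$-th terms of the two series for $y_j$ have norms at most $4^{-k-1}\|g_{j-k}\|$ and $4^{-k}\|g_{j+1+k}\|$. The $k$-th terms of the last two series are at most $4^{-|k|}\|g_{j-k}\|$ and $2\cdot4^{-|k|}\|g_{j-k}\|$. The bound follows.
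\end{proof}

When $g$ has finite support, the last two formulas say that $\sum_jz^{2j}(\alpha_{j-1}+z\beta_j-g_j)=0$. This is the vanishing of the reflection coefficient in the Born approximation.

\subsection{Proof of Proposition~\ref{prop:cancel}}
Let $\delta\leq1/4$ be small and take $\varepsilon=\delta^2$. We have $\|z+1/z\|=4$, and the $n$-th Taylor coefficients in $\zeta$ of $p,q,\tilde q$ are at most $\varepsilon8^{-n}$. Hence, for real $|\alpha|\leq1/4$, these three functions define elements of $\W$ of norm at most $2\varepsilon$. By the Cauchy estimate in $\alpha$, these elements are $8\varepsilon$-Lipschitz in $\alpha$. On the ball $\sup_j\|\xi_j\|\leq\delta$ we also have $\|(1+y_j)^{-1}\|\leq4/3$. Thus~\eqref{defg} gives, with an absolute constant,
\begin{equation}\label{gest}
\|g_j(c,\xi)\|\leq C\delta^2,\qquad
\|g_j(c,\xi)-g_j(c,\xi')\|\leq C\delta\max_{i\in\{j-1,j\}}\|\xi_i-\xi_i'\|.
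\end{equation}
By Lemma~\ref{lem:lin}, if $\delta$ is small enough, $\xi\mapsto\mathcal Gg(c,\xi)$ is a contraction of the ball. Its fixed point $\xi(c)$ solves~\eqref{ric}. It is unique, and it is the limit of the iterates of $0$. This proves (1).

For (2), let $r_i$ be the minimum of $N$ and of the distance from $i$ to $\{l:c_l\neq c_l'\}$, and put
\[
S=\sup_i2^{r_i}\|\xi_i(c)-\xi_i(c')\|<\infty.
\]
The function $g_i$ involves only the labels $c_{i-1}$ and $c_i$. If they agree with $c'_{i-1}$ and $c'_i$, we use the second bound in~\eqref{gest}. Otherwise $r_i\leq1$, and we use the first one. In both cases,
\[
\|g_i(c,\xi(c))-g_i(c',\xi(c'))\|\leq C(\delta S+\delta^2)2^{-r_i}.
\]
Since $r_j-r_i\leq|i-j|$, Lemma~\ref{lem:lin} gives $S\leq C(\delta S+\delta^2)$. So $S\leq\delta$ for small $\delta$, and (2) follows.

For (3), take $z=\e^{\iu k}$ with $0<k<\pi$, so that $\zeta=2\cos k$. The coefficients $y_{j,n}$ are real, and $|\sin((n+1)k)|\leq(|n|+1)\sin k\leq2^{|n|}\sin k$. Therefore
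\begin{equation}\label{imm}
|\Im m_j-\sin k|\leq\|y_j\|\sin k\leq\tfrac14\sin k.
\end{equation}
The $a_j$ are real and non-zero. Define $u_0=1$ and $a_ju_{j+1}=m_ju_j$ for all $j\in\Z$. By~\eqref{ric}, $u$ solves~\eqref{jac}. The imaginary part of~\eqref{ric} is $\Im m_j=a_{j-1}^2|m_{j-1}|^{-2}\Im m_{j-1}$, which means that $|u_j|^2\Im m_j$ does not depend on $j$. By~\eqref{imm}, $u$ is bounded. As $u_1/u_0$ is not real, $u$ and $\bar u$ span the space of solutions. \qed

\section{Absolutely continuous spectrum on the lattice}\label{sec:4}

\subsection{Wells and barriers}
A \emph{marked configuration} $X$ is a sequence of integers $(x_j)_{j\in\Z}$ with gaps $\ell_j=x_{j+1}-x_j\in\{2,3\}$, each $x_j$ carrying a mark $\tau_j\in[1,2]$. Configurations that differ by a shift of the index $j$ are identified.

\begin{prop}\label{prop:wells}
For every sufficiently large $\lambda$, there is a measurable map $X\mapsto V_X$, with values in the potentials on $\Z$ bounded by $2\lambda^2$, which commutes with translations and satisfies:
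\begin{enumerate}
\item $V_X$ is transparent on $(-2\lambda^{-2},2\lambda^{-2})$;
\item $|V_X(x_j)|\leq1$, $V_X\geq\lambda/3>1$ at all other sites, and $V_X(x_j+1)=\lambda\tau_j$ whenever $\ell_j=3$;
\item if $X$ and $X'$ have the same marked points in $[-N,N]$, then $|V_X(0)-V_{X'}(0)|\leq C_\lambda2^{-N/3}$.
\end{enumerate}
\end{prop}

\begin{proof}
The labels are $c_j=(\ell_j,\tau_j)$. For a label $(\ell,\tau)$ and a complex $|\alpha|\leq1/2$, put $\Lambda=\lambda^2(1+\alpha)^{-1/2}$ and
\[
B=(\Lambda)\quad\text{if }\ell=2,\qquad
B=\begin{pmatrix}\lambda\tau&1\\1&(\Lambda+1)/(\lambda\tau)\end{pmatrix}\quad\text{if }\ell=3.
\]
In both cases $\det B=\Lambda$ and $\|B^{-1}\|\leq C/\lambda$. Let $R(E)=(B-E)^{-1}$. For $E=\lambda^{-2}\zeta$ with $|\zeta|\leq8$, the resolvent identity gives
\begin{equation}\label{res}
\lambda^2\|R(E)-R(0)\|\leq C\lambda^{-2}.
\end{equation}
Let $R^-$ and $R^+$ be the first and last diagonal entries of $R$, and let $R^\circ$ be its upper right entry. The three coincide when $\ell=2$. We have $R^\circ(0)=\pm1/\Lambda$, so $(\lambda^2R^\circ(0))^2=1+\alpha$.

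Given real $\alpha_j,\beta_j\in[-1/4,1/4]$, let $B_j$ and $R_j$ be the matrices associated with $(c_j,\alpha_j)$. On the $\ell_j-1$ sites strictly between $x_j$ and $x_{j+1}$, we define $V_X$ as the diagonal of $B_j$. Thus $B_j$ is the restriction of $H$ to these sites. At the remaining sites we put
\[
V_X(x_j)=R_j^-(0)+R^+_{j-1}(0)+\lambda^{-2}\beta_j.
\]
Property (2) and the bound $2\lambda^2$ hold for large $\lambda$.

Let $H\psi=E\psi$ with $E=\lambda^{-2}\zeta$ and $\zeta\in(-2,2)$, and put $u_j=\psi(x_j)$. Between $x_j$ and $x_{j+1}$, $\psi$ equals $-R_j(E)(u_j\delta_{x_j+1}+u_{j+1}\delta_{x_{j+1}-1})$. In particular, $\psi$ is bounded if $u$ is, and
\[
\psi(x_j+1)=-R_j^-(E)u_j-R_j^\circ(E)u_{j+1},\qquad
\psi(x_j-1)=-R_{j-1}^\circ(E)u_{j-1}-R^+_{j-1}(E)u_j.
\]
We insert this in the equation at the site $x_j$ and multiply by $\lambda^2$. We find~\eqref{jac}, with
\[
a_j=-\lambda^2R_j^\circ(E),\qquad
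b_j=\beta_j-\lambda^2\big(R_j^-(E)-R_j^-(0)\big)-\lambda^2\big(R^+_{j-1}(E)-R^+_{j-1}(0)\big).
\]
By~\eqref{res}, these coefficients have the form~\eqref{coef} with $|p|,|q|,|\tilde q|\leq C\lambda^{-2}$. For large $\lambda$, we can therefore choose $\alpha_j$ and $\beta_j$ as in Proposition~\ref{prop:cancel}. This gives (1), the measurability and the commutation with translations.

Finally, let $x_j\leq0<x_{j+1}$. For fixed $x_j$ and fixed labels, $V_X(0)$ is a Lipschitz function of $\alpha_{j-1},\alpha_j,\beta_j$. Under the hypothesis of (3), the labels of $X$ and $X'$ agree for $|i-j|\leq N/3-2$, and Proposition~\ref{prop:cancel}(2) concludes the proof.
\end{proof}

For example, take $x_j=3j$ and independent marks with any common law on $[1,2]$. Then $V_X$ is an Anderson potential $\lambda\tau_j$ on one third of the sites, and the other sites cancel its backscattering on a whole band.

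\subsection{Choice of the configuration}

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
We use the simplest case of Krieger's marker construction~\cite{Kr}. As $T$ has no fixed point, compactness gives a partition of $\Omega$ into clopen sets $U_1,\dots,U_r$ with $U_i\cap TU_i=\emptyset$. Put
\[
F_1=U_1,\qquad F_{i+1}=F_i\cup\big(U_{i+1}\setminus(TF_i\cup T^{-1}F_i)\big),\qquad F=F_r.
\]
Then $F$ is clopen, $F\cap TF=\emptyset$ and $T^{-1}F\cup F\cup TF=\Omega$. Hence all the gaps of $X(\omega)=\{n:T^n\omega\in F\}$ are equal to $2$ or $3$.

Give every point the mark $1$ and set $f(\omega)=V_{X(\omega)}(0)$. Then $V_\omega=V_{X(\omega)}$, which is transparent on $(-2\lambda^{-2},2\lambda^{-2})$. The indicator function of $F$ depends on finitely many coordinates, so $f$ is H\"older by Proposition~\ref{prop:wells}(3). It is not constant, by Proposition~\ref{prop:wells}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
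By Rokhlin's lemma, there is a set $F$ of positive measure such that $F,TF,\dots,T^4F$ are disjoint. Almost every orbit visits $F$ infinitely often in both directions, with gaps at least $5$. Divide each gap into a first cell of length $3$, followed by cells of length $2$ and, if parity requires it, by a last cell of length $3$. The left ends of the cells form a configuration $X(\omega)$.

Fix a Borel injection $h:\Omega\to(1,2]$. Give the mark $h(T^n\omega)$ to each $n$ with $T^n\omega\in F$, and the mark $1$ to the other points of $X(\omega)$. Set again $f(\omega)=V_{X(\omega)}(0)$, so that $V_\omega=V_{X(\omega)}$ is transparent on $(-2\lambda^{-2},2\lambda^{-2})$.

By Proposition~\ref{prop:wells}(2), $V_\omega$ determines the cells and the marks of those of length $3$. Any such mark larger than $1$, at a site $n$, determines $T^n\omega$ and thus $\omega$.
\end{proof}

\section{Absolutely continuous spectrum on the line}\label{sec:5}

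We prove Theorem~\ref{thm:line}. Let $X=\{x_j\}_{j\in\Z}\in\mathcal X_L$, with $L\geq1$, and write
\[
d_{jk}=|x_j-x_k|,\qquad\bar x_{jk}=\tfrac12(x_j+x_k),\qquad s_j(x)=\sech(x-x_j),\qquad[f,g,h]_a(x)=f(x)\int_a^xgh .
\]
We are going to solve the system
\begin{equation}\label{sys}
w_j'+\sum_{k\in\Z}[w_k,w_k,w_j]_{\bar x_{jk}}=0,\qquad w_j(x_j)=1,
\end{equation}
with $w_j$ close to $s_j$, and to set $V_X=-2\sum_jw_j^2$. This is modelled on the classical expression of a reflectionless potential as a sum of squared bound states. Note that $s_j'+[s_j,s_j,s_j]_{x_j}=0$. In this section, constants do not depend on $X$ or $L$.

\subsection{The linearized equation}
Define
\[
\D_jv=v'+\tanh(\cdot-x_j)\,v+2[s_j,s_j,v]_{x_j}+\sum_{k\neq j}[s_k,s_k,v]_{x_j}.
\]

\begin{lemma}\label{lem:volt}
There is an absolute constant $\theta\in(0,1/8)$ such that, for every continuous $h$, the solution of $\D_jv=h$, $v(x_j)=0$, satisfies
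\[
|v(x)|\leq2\left|\int_{x_j}^x\e^{-2\theta|x-y|}|h(y)|\,\dd y\right|.
\]
\end{lemma}

\begin{proof}
By translation and reflection, we may take $x_j=0$ and $x\geq0$. The equation is of Volterra type, with kernel
\[
N(x,x')=s_j(x)s_j(x')+\sum_{k\in\Z}s_k(x)s_k(x')\leq C\e^{-|x-x'|/2}.
\]
It has a unique solution, $v(x)=\int_0^xG(x,y)h(y)\,\dd y$. Here $G(\cdot,y)$ solves the homogeneous equation on $[y,\infty)$, with integrals starting at $y$ and $G(y,y)=1$.

We use an exponential weight, as in the Combes--Thomas argument. The function $\chi(x)=\e^{2\theta(x-y)}G(x,y)$ satisfies
\[
\chi'(x)+(\tanh x-2\theta)\chi(x)+\int_y^x\e^{2\theta(x-x')}N(x,x')\chi(x')\,\dd x'=0.
\]
Multiply by $2\chi$, integrate over $[y,b]$, and put $J(b)=\int_y^b\chi^2$. The kernel $N$ contributes a sum of squares $(\int_y^bs_k\chi)^2$, which is non-negative. The remaining kernel $(\e^{2\theta(x-x')}-1)N(x,x')$ is at most $C\theta\e^{-(x-x')/8}$, so it contributes at most $C\theta J(b)$ in absolute value, by Young's inequality. Hence, with an absolute constant $C_1$,
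\[
\chi(b)^2+2\int_y^b\tanh(x)\chi(x)^2\,\dd x\leq1+C_1\theta J(b).
\]
Since $2\tanh x\geq1$ for $x\geq1$ and $J$ is increasing, we get
\[
J(b)\leq\sup_{[y,b]}\chi^2+2\int_y^b\tanh(x)\chi(x)^2\,\dd x\leq2+2C_1\theta J(b).
\]
If $C_1\theta\leq1/4$, this gives $J(b)\leq4$, and then $\chi(b)^2\leq2$.
\end{proof}

We fix this $\theta$ and introduce the weights $\rho(x)=\e^{-\theta|x|}(1+|x|)^{-2}$ and $\rho_j=\rho(\cdot-x_j)$. For all $x,x'$,
\begin{equation}\label{conv}
\int_\R\rho(x-y)\rho(y-x')\,\dd y+\sum_k\rho(x-x_k)\rho(x_k-x')\leq C\rho(x-x'),
\end{equation}
because, in each product, one of the two distances is at least $|x-x'|/2$. Moreover,
\begin{equation}\label{sech}
s_j(x)\leq C\e^{-|x-x_j|/2}\rho_j(x).
\end{equation}
By Lemma~\ref{lem:volt} and~\eqref{conv}, the solution operator $\D_j^{-1}$ is bounded for the norms $\|v\|_\infty$ and $\|v/\rho_j\|_\infty$.

\subsection{Construction of the potential}

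\begin{lemma}\label{lem:fix}
For $L$ large enough, system~\eqref{sys} has a real solution with $|w_j|\leq C\rho_j$, which depends on $X$ measurably and commutes with translations. If $\hat w$ is the solution associated with $X'$, and if $x_j\in X\cap X'$ has the same index in both sets, then
\[
\|w_j-\hat w_j\|_\infty\leq C\e^{-\theta\dist(x_j,X\triangle X')/4}.
\]
\end{lemma}

\begin{proof}
Write $w_j=s_j+v_j$. Since $[v_j,s_j,s_j]_{x_j}=\tanh(\cdot-x_j)v_j$, system~\eqref{sys} is equivalent to
\begin{equation}\label{fix}
v_j=-\D_j^{-1}\Big(Q_j+\sum_{k\neq j}P_{jk}\Big).
\end{equation}
Here $Q_j$ is the part of $[w_j,w_j,w_j]_{x_j}$ of degree at least two in $v_j$. With $\bar x=\bar x_{jk}$, the other terms are
\begin{align}
P_{jk}&=[w_k,w_k,w_j]_{\bar x}-[s_k,s_k,v_j]_{x_j}\label{P1}\\
&=[w_k,w_k,s_j]_{\bar x}+\big([w_k,w_k,v_j]_{\bar x}-[s_k,s_k,v_j]_{\bar x}\big)-s_k\int_{x_j}^{\bar x}s_kv_j.\label{P2}
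\end{align}
For $\delta\leq1$, let $\mathcal B$ be the set of sequences of real continuous functions with $|v_j|\leq\delta\rho_j$. It is complete for the distance $\sup_j\|v_j-\hat v_j\|_\infty$. We write $d=d_{jk}$.

\emph{Invariance of $\mathcal B$.} We have $|Q_j|\leq C\delta^2\rho_j$. Consider the first term of~\eqref{P2} at a point $x$. If $x$ is closer to $x_k$ than to $x_j$, then $s_j\leq C\e^{-d/4}\rho_j$ between $\bar x$ and $x$, by~\eqref{sech}. By~\eqref{conv}, the term is then at most $C\e^{-d/4}\rho(d)\rho_k(x)$. Otherwise $\rho_k(x)\leq\rho_j(x)$, and the term is at most $C\rho(d)\rho_j(x)$.

The second term of~\eqref{P2} is at most $C\delta^2\rho(d)\rho_k$. The third is at most $C\e^{-d/4}\rho(d)\rho_k$, by~\eqref{sech} applied to $s_k$ between $x_j$ and $\bar x$. Summing over $k$ with~\eqref{conv}, we see that the right-hand side of~\eqref{fix} is at most $C(\delta^2+\e^{-\theta L})\rho_j$.

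\emph{Contraction.} Let $v,\hat v\in\mathcal B$ and $\Delta_j=\|v_j-\hat v_j\|_\infty$. Replacing $v_j$ by $\hat v_j$ changes $Q_j$ by at most $C\delta\Delta_j$. By~\eqref{P2}, it changes $P_{jk}$ by at most $C(\delta+\e^{-d/4})\Delta_j\rho_k$.

By~\eqref{P1}, replacing $v_k$ by $\hat v_k$ changes $P_{jk}(x)$ by at most
\[
C\Delta_k\Big(\rho(d)+\rho_k(x)\Big|\int_{\bar x}^x\rho_j\Big|\Big)\leq C\e^{-\theta d/2}\Delta_k.
\]
Indeed, either $|x-x_k|\geq d/2$, or the interval of integration lies at distance at least $d/2$ from $x_j$. As $\sum_k\rho_k\leq C$, the right-hand side of~\eqref{fix} changes, in uniform norm, by at most
\begin{equation}\label{lip}
C(\delta+\e^{-L/4})\Delta_j+C\sum_{k\neq j}\e^{-\theta d_{jk}/2}\Delta_k.
\end{equation}
We take $\delta$ small and then $L$ large. The map~\eqref{fix} is then a contraction of $\mathcal B$. Its unique fixed point commutes with translations, and it is measurable in $X$ as a limit of iterates.

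\emph{Locality.} We index the points of $X$ and $X'$ so that common points have the same index; the ordering plays no role in~\eqref{sys}. For a common point, let $\Delta_j=\|w_j-\hat w_j\|_\infty$ and $r_j=\dist(x_j,X\triangle X')$. We apply the operator $\D_j$ of $X$ to $v_j-\hat v_j$. The terms coming from common points are estimated as above. A point $x_k\in X\triangle X'$ contributes through $P_{jk}$ and possibly through $[s_k,s_k,\hat v_j]_{x_j}$, and both are at most $C\rho(d_{jk})$. Hence $\Delta_j$ is bounded by~\eqref{lip}, with the sum restricted to common points, plus $C\e^{-\theta r_j}$.

The finite number $S=\sup_j\e^{\theta\min(r_j,n)/4}\Delta_j$ therefore satisfies $S\leq C(\delta+\e^{-\theta L/4})S+C$. For $\delta$ small and $L$ large, it is bounded uniformly in $n$, which is the claim.
\end{proof}

We set $V_X=-2\sum_jw_j^2$. Property (2) of Theorem~\ref{thm:line} follows, for large $L$, from $w_j(x_j)=1$ and $|w_j|\leq C\rho_j$. Property (3) follows from
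\[
|V_X(x)-V_{X'}(x)|\leq C\sum_{x_j\in X\cup X'}\rho_j(x)\,\e^{-\theta\dist(x_j,X\triangle X')/4}\leq C\e^{-\theta\dist(x,X\triangle X')/4}.
\]

\subsection{Continuation of the Weyl function}
Let $A(x)$ be the real symmetric matrix with entries $A_{jk}(x)=-\int_{\bar x_{jk}}^xw_jw_k$. By~\eqref{conv}, $|A_{jk}|\leq C\rho(d_{jk})$, so $A(x)$ is bounded on $\ell^2(\Z)$, uniformly in $x$. The vector $w(x)=(w_j(x))_j$ is bounded and continuous in $\ell^2(\Z)$. In their integrated form, \eqref{sys} and the definition of $A$ show that $w$ and $A$ are $C^1$ in norm, with
\begin{equation}\label{ode}
w'=Aw,\qquad A'=-ww^{T}.
\end{equation}
A solution of a polynomial differential equation in a Banach space is real-analytic. So is, therefore, $V_X=-2\|w\|^2$.

For non-real $\kappa$, or real $\kappa>\sup_x\|A(x)\|$, put
\[
\phi(x,\kappa)=w(x)^T(\kappa-A(x))^{-1}w(x),\qquad m=\phi-\kappa.
\]
This is the form of the Weyl function in Marchenko's class~\cite{Ma}. From~\eqref{ode},
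\[
\phi'=2w^TA(\kappa-A)^{-1}w-\phi^2=2\kappa\phi+V_X-\phi^2,
\]
that is, $m'+m^2=V_X+\kappa^2$. Thus $\psi(x)=\exp\int_0^xm$ solves $H\psi=-\kappa^2\psi$.

Now take $\kappa=-\iu k$ with $k>0$. Then
\[
\Im m=k\big(1+w^T(k^2+A^2)^{-1}w\big)\geq k.
\]
The Wronskian $\Im(\bar\psi\psi')=|\psi|^2\Im m$ is a positive constant. Hence $\psi$ is bounded, and $\psi,\bar\psi$ span the solutions at the energy $k^2$. This proves property (1) and completes the proof of Theorem~\ref{thm:line}. \qed

\begin{remark}
The construction also applies to Dirac operators. For a large real $\kappa$, the function $q=-m(\cdot,\kappa)$ is a bounded, non-constant, stationary function of $X$, and $q^2-q'=V_X+\kappa^2$. The square of
\[
\begin{pmatrix}0&-\frac{\dd}{\dd x}+q\\ \frac{\dd}{\dd x}+q&0\end{pmatrix}
\]
is the direct sum of $H+\kappa^2$ and of an operator unitarily equivalent to it off the kernels. This Dirac operator thus has purely absolutely continuous spectrum in $\{|E|>\kappa\}$. In particular, the independence assumption of~\cite{Za} cannot be weakened to mixing.
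\end{remark}

\section{Positivity of the Lyapunov exponent under fast decay}\label{sec:6}

We return to the lattice. The Weyl functions $m_\pm$ and the term \emph{reflectionless} are defined in Appendix~\ref{app}. The next lemma is a version of~\cite[Lemma~3.2]{Za} in which the background need not be periodic and the perturbation need not have compact support. The matrix $Y$ in its proof is a holonomy of the kind used in~\cite{ADZ}.

\begin{lemma}\label{lem:uniq}
Let $V$ and $\tilde V$ be bounded by $M$ and reflectionless on the same set $Z\subset[-M-2,M+2]$ of positive measure. If $V(n)-\tilde V(n)=O(\e^{-K|n|})$ as $n\to-\infty$, with $K>2\log(2M+5)$, then $V=\tilde V$.
\end{lemma}

\begin{proof}
Objects associated with $\tilde V$ carry a tilde. Let
\[
S_n=\begin{pmatrix}z-V(n)&-1\\1&0\end{pmatrix},\qquad\Phi_N=S_0S_{-1}\cdots S_{-N+1},\qquad Y_N=\tilde\Phi_N\Phi_N^{-1}.
\]
On the disc $\mathbb D=\{|z|<M+4\}$, we have $\|S_n^{\pm1}\|\leq2M+5$. Moreover, $\|\tilde S_nS_n^{-1}-I\|=|V(n)-\tilde V(n)|$. So $\|Y_{N+1}-Y_N\|\leq C(2M+5)^{2N}\e^{-KN}$, and $Y_N$ converges on $\mathbb D$ to a holomorphic function $Y$. It has determinant $1$ and is real on the real axis.

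We first compare the Weyl solutions at $-\infty$ for $|z|>M+3$. The ratios $r_n=\psi_-(n-1)/\psi_-(n)$ satisfy $1/r_n=z-V(n-1)-r_{n-1}$ and $|r_n|\leq(|z|-M-1)^{-1}\leq1/2$. The bounded sequence $\epsilon_n=1/\tilde r_n-1/r_n$ thus obeys
\[
|\epsilon_n|\leq|V(n-1)-\tilde V(n-1)|+\tfrac14|\epsilon_{n-1}|.
\]
Hence $|\epsilon_n|\leq C\e^{-K|n|}$ for $n\leq0$, uniformly in $z$. It follows that
\[
t_-(z)=\lim_{N\to\infty}\frac{\psi_-(-N)}{\tilde\psi_-(-N)}=\prod_{n\leq0}\frac{r_n}{\tilde r_n}=\prod_{n\leq0}(1+r_n\epsilon_n)
\]
is holomorphic and non-zero for $|z|>M+3$, and tends to $1$ at infinity. We also have
\[
Y_N\binom{m_-}{1}=\frac{\psi_-(-N)}{\tilde\psi_-(-N)}\binom{\tilde m_-}{1}-\psi_-(-N)\,\epsilon_{-N+1}\,\tilde\Phi_N\binom10 .
\]
On the annulus $M+3<|z|<M+4$, the last term tends to $0$. Therefore $Y\binom{m_-}1=t_-\binom{\tilde m_-}1$ there.

Consider now the functions
\[
F_\pm=\det\left(Y\binom{m_\pm}1,\binom{\tilde m_\pm}1\right),
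\]
which are holomorphic on the connected set $\mathbb D\setminus[-M-2,M+2]$. We have just seen that $F_-$ vanishes on the annulus, hence identically. Since $Y$ is real on $Z$ and both potentials are reflectionless, $F_+(E+\iu0)=\overline{F_-(E+\iu0)}=0$ for almost every $E\in Z$. By the Luzin--Privalov theorem, $F_+$ vanishes identically too.

On the annulus, we thus have $Y\binom{m_+}1=t_+\binom{\tilde m_+}1$ for some $t_+$. The condition $\det Y=1$ gives
\[
t_+=\frac{m_--m_+}{t_-(\tilde m_--\tilde m_+)},
\]
and we obtain
\[
Y=\frac1{m_--m_+}\begin{pmatrix}t_-\tilde m_--t_+\tilde m_+&t_+\tilde m_+m_--t_-\tilde m_-m_+\\t_--t_+&t_+m_--t_-m_+\end{pmatrix}.
\]
The right-hand side is holomorphic in $|z|>M+3$, where $|m_+|,|\tilde m_+|\leq1/2$ and $|m_-|,|\tilde m_-|\geq2$. So $Y$ extends to an entire function. At infinity, $m_-$ and $\tilde m_-$ are $z+O(1)$, $m_+$ and $\tilde m_+$ are $O(1/z)$, and $t_\pm\to1$. Hence $Y\to I$, and $Y=I$ by Liouville's theorem. We conclude that $m_\pm=\tilde m_\pm$, and so $V=\tilde V$.
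\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Suppose that $Z=\{E:\gamma(E)=0\}$ has positive measure. It is contained in $[-M-2,M+2]$, with $M=\|f\|_\infty$. As $f$ is continuous and the measure has full support, Theorem~\ref{thm:kotani} shows that every $V_\omega$ is reflectionless on $Z$.

Fix $\omega$, and let $\omega'$ agree with $\omega$ on some left half-line. Then $V_\omega(n)-V_{\omega'}(n)=O(\e^{-K|n|})$ as $n\to-\infty$, so $f(\omega')=f(\omega)$ by Lemma~\ref{lem:uniq}. In a mixing subshift of finite type, such points $\omega'$ are dense. Hence $f$ is constant, a contradiction. The last assertion follows from Theorem~\ref{thm:kotani}.
\end{proof}

\appendix
\section{Facts from Weyl--Titchmarsh theory}\label{app}

Transparency gives absolutely continuous spectrum through subordinacy theory.

\begin{theorem}[\cite{Gi,St,Si96}; for the lattice, see also {\cite[Chapter~3]{Te}}]
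Let $V$ be a bounded real potential on $\Z$ or $\R$, and let $I$ be an open interval. If all the solutions of $H\psi=E\psi$ are bounded for every $E\in I$, then $I\subset\sigma(H)$ and the spectrum of $H$ is purely absolutely continuous in $I$.
\end{theorem}

Let now $V:\Z\to[-M,M]$. For $z\notin[-M-2,M+2]$, let $\psi_\pm$ be the solution of $H\psi=z\psi$ which is square-summable at $\pm\infty$ and has $\psi_\pm(0)=1$. The Weyl functions $m_\pm(z)=\psi_\pm(1)$ are holomorphic on this set. For $|z|>M+3$, they are given by
\[
m_+=\cfrac1{z-V(1)-\cfrac1{z-V(2)-\cdots}}\ ,\qquad m_-=z-V(0)-\cfrac1{z-V(-1)-\cdots}\ .
\]
These continued fractions give the bounds used in Section~\ref{sec:6}. Their expansions at infinity show that the pair $(m_+,m_-)$ determines $V$.

The functions $-m_+$ and $m_-$ are Herglotz, so they have finite non-tangential limits almost everywhere on $\R$. The potential is \emph{reflectionless} on $Z$ if $m_+(E+\iu0)=\overline{m_-(E+\iu0)}$ for almost every $E\in Z$. We use the Luzin--Privalov theorem in the following form: a holomorphic function on a half-disc, whose non-tangential limits vanish on a subset of positive measure of the diameter, is zero.

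\begin{theorem}[\cite{Ko84,Si83,Ko89,Re}]\label{thm:kotani}
Let $V_\omega$ be a bounded ergodic potential on $\Z$ and let $Z=\{E\in\R:\gamma(E)=0\}$. If $Z$ has measure zero, then almost surely $H_\omega$ has no absolutely continuous spectrum. Otherwise, $V_\omega$ is almost surely reflectionless on $Z$. Moreover, the set of potentials bounded by $M$ and reflectionless on $Z$ is closed under pointwise convergence.
\end{theorem}

\end{document}
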